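\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Kt}{K^{\mathrm{top}}_{*}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Baum--Connes conjecture for foliations]{The Baum--Connes conjecture for foliations of codimension one and for analytic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Baum--Connes conjecture for a foliation says that the K-theory of its $C^*$-algebra is computed by the analytic indices of invariant elliptic families. We prove the conjecture, with arbitrary coefficients, for every smooth foliation of codimension one whose holonomy groupoid is Hausdorff. For transversely real analytic foliations of any codimension, we prove that the assembly map is injective, and we reduce its surjectivity to the conjecture for linear groups. The reduction settles the conjecture for transversely holomorphic foliations of complex codimension one.
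\end{abstract}

\maketitle

\section{Introduction}

This paper proves two theorems about the Baum--Connes assembly map
\[ \mu_A:\Kt(G;A)\to K_*(A\rtimes_r G) \]
of a holonomy groupoid $G$, with coefficients in a separable $G$-$C^*$-algebra $A$ (\cite{Tu1,Tu2}). The foliated manifold need not be compact.

\begin{theorem}\label{thm:one}
Let $G$ be the holonomy groupoid of a $C^\infty$ foliation of codimension one. If $G$ is Hausdorff, then $\mu_A$ is an isomorphism for every $A$.
\end{theorem}

\begin{theorem}\label{thm:an}
Let $G$ be the (necessarily Hausdorff) holonomy groupoid of a transversely real analytic foliation of codimension $q$.
\begin{enumerate}
\item[(i)] The map $\mu_A$ is injective for every $A$.
\item[(ii)] It is an isomorphism for every $A$ if $q=2$ and the holonomy preserves an analytic transverse conformal structure or area form.
\item[(iii)] It is an isomorphism for every $A$ if the Baum--Connes conjecture with coefficients holds for the Lie group $GL_q(\R)$ and for all countable groups of real matrices, taken with the discrete topology.
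\end{enumerate}
\end{theorem}

The problem comes from index theory. An invariant elliptic family on a proper, $G$-compact $G$-manifold has an analytic index in $K_0(C^*_r(G))$; see \cite[II.10]{ConnesBook}, and Paterson's construction \cite{Pat} by the methods of the families index theorem. The assembly map collects these indices. The conjecture of Baum and Connes, stated for foliations in 1982 (\cite{BC,ConnesSurvey}), says that every K-theory class is an index and that all relations among indices are topological. Higson, Lafforgue and Skandalis \cite{HLS} disproved it for certain foliations with non-Hausdorff holonomy groupoid. The preprints \cite{OA1,OA2} disprove it for discrete groups, and so for general Hausdorff Lie groupoids. Neither result decides the case of a smooth foliation whose holonomy groupoid is Hausdorff.

The main earlier result is that of Tu \cite{Tu2}, who proved the conjecture for a-T-menable groupoids by extending the work of Higson and Kasparov \cite{HK}. It covers amenable foliations, such as the codimension one examples of \cite{Torpe}. Injectivity is known for bolic groupoids (\cite{Tu1}) and for \'etale groupoids that are strongly amenable at infinity (\cite{BP}). For diffeomorphism groups, there are Connes's theorem on Gelfand--Fuchs classes (\cite{ConnesTFC}) and injectivity theorems under discreteness or embedding hypotheses (\cite{GWXY,DT}). The theorems above assume nothing about the geometry of the leaves or the discreteness of the holonomy.

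The proof lets the holonomy act on a compact space of transverse charts. A Bott element of very high dimension carries a given K-theory class to a finite-dimensional approximation of this action, and an analytic index brings it back. A second Bott element, built recursively, moves the class close to the measures that have a spectral gap. We show that each such measure charges a coset of a local Lie group, and there the results on linear groups in \cite{GHW} apply.

Several ideas are borrowed. Slowly varying Bott elements come from \cite{HK,Yu}, and the passage to subgroupoids generated over small open sets is in the spirit of \cite{GWY}. The transverse operator is that of Hilsum and Skandalis \cite{HS}. The recursion is Blackwell's approachability argument \cite{Bl}, run with exponential weights \cite{FS}. Comparing the magnified pictures of a measure at its different points is the method of sceneries (cf.\ \cite{Ho}), and Zimmer \cite{Zi} applied spectral gap to local data of a related kind.

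The restrictions in the theorems should be noted. Part (iii) of Theorem~\ref{thm:an} is conditional. Its hypothesis on countable groups is necessary: a finitely generated subgroup of $GL_N(\R)$ acts faithfully on $\R P^N$ with a fixed point, and the conjecture with coefficients for a suspension of this action implies it for the group. Smooth, non-analytic foliations of codimension at least two are not treated. The obstacle is that our finite-dimensional approximations have to be $O(q)$-invariant.

Section 2 assembles the facts that we need about the assembly map. Section 3 gives the recursive construction, and Section 4 produces the local Lie groups. In Section 5 these two results are applied to the holonomy. The last section constructs the index map and completes the proofs.

\section{Preliminaries on the assembly map}

From now on, groupoids are second countable, locally compact, Hausdorff and \'etale. The assembly map is Morita invariant, so we replace $G$ by its restriction to a complete transversal $M$, a countable disjoint union of copies of $\R^q$. The arrows of $G$ are then germs of diffeomorphisms, and we identify an open bisection with the diffeomorphism that it defines. Since $G$ is Hausdorff, two continuous sections of the source map over a connected set coincide if they agree at one point. So an arrow has at most one \emph{continuation} over a connected set.

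A groupoid or locally compact group is said to have (I) if its assembly map is injective for all separable coefficients, and (B) if it is always bijective. We use the following results.
\begin{enumerate}
\item[(a)] Amenable groupoids and a-T-menable groups have (B) (\cite{Tu2,HK}). A groupoid is amenable if and only if its reduced $C^*$-algebra is nuclear (\cite{AR}). For a $\cG\ltimes Y$-algebra, the assembly maps of $\cG$ and $\cG\ltimes Y$ agree (\cite[Lemma 4.1]{STY}).
\item[(b)] Call a $\cG$-algebra \emph{weakly contractible} if its pull-back to $\underline E\cG$ is zero in equivariant KK-theory. Up to $KK^{\cG}$-equivalence, every $A$ receives an equivariant $^*$-homomorphism $\varphi:P\to A$ with weakly contractible cone, where $P$ lies in the localizing subcategory generated by the proper algebras. The map induced by $\varphi\rtimes_r\cG$ on K-theory is $\mu_A$ (\cite[Theorems B, C and \S1.1]{BP}). So (B) means that $K_*(N\rtimes_r\cG)=0$ for all weakly contractible $N$.
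\item[(c)] If $\cG$ acts amenably on a space whose anchor map is proper and has a continuous section, then $\cG$ has (I) (\cite[Theorem A]{BP}).
\item[(d)] If a group $\Gamma$ has (B), and $K_*(B\rtimes F)=0$ for all compact subgroups $F$, then $K_*(B\rtimes_r\Gamma)=0$ (\cite{CEO}).
\item[(e)] A countable linear group acts amenably on some compact metrizable space, and a countable subgroup of $SL_2(\C)$ is a-T-menable (\cite{GHW}).
\end{enumerate}

\begin{lemma}\label{lem:pull}
Let $\pi:\cH\to\cG$ be a continuous homomorphism that is injective on each source fiber, and let $\varphi$ be as in \textup{(b)}. Then $\pi^*\varphi\rtimes_r\cH$ induces the assembly map of $\cH$ for $\pi^*A$.
\end{lemma}
\begin{proof}
Pushing forward measures, in the standard models, gives an equivariant map $\underline E\cH\to\pi^*\underline E\cG$. So $\pi^*$ preserves weak contractibility, and $\pi^*\varphi$ is an isomorphism on $\Kt$. It remains to see that assembly is bijective for $\pi^*P$. The algebras $P$ with this property form a localizing subcategory, so we may suppose that $P$ is an algebra over a proper $\cG$-space $W$. The restriction of $\cH\ltimes\pi^*W$ to a relatively compact open set has source fibers of bounded cardinality. Hence $\cH\ltimes\pi^*W$ is amenable, and (a) applies.
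\end{proof}

By a \emph{$\Gamma$-bundle} over $\cG$ we mean a principal $\Gamma$-bundle $\hat Y\to\cG^0$ with a commuting action of $\cG$. Let $B=(A\otimes_{\cG^0}C_0(\hat Y))\rtimes_r\cG$. For each closed subgroup $F$ of $\Gamma$, there is the usual Morita equivalence
\begin{equation}\label{eq:mor}
B\rtimes_rF\ \sim\ (A\otimes_{\cG^0}C_0(\hat Y/F))\rtimes_r\cG .
\end{equation}
In particular, by nuclearity, $\cG$ is amenable when $\Gamma$ and $\cG\ltimes\hat Y$ are. An example is the frame bundle $\Fr$ of $M$, a $GL_q(\R)$-bundle over $G$. Put $K=O(q)$.

\begin{lemma}\label{lem:frame}
If $G\ltimes(\Fr/K)$ has \textup{(I)}, then so has $G$. If $G\ltimes(\Fr/K)$ and $GL_q(\R)$ have \textup{(B)}, then so has $G$.
\end{lemma}
\begin{proof}
Pull Kasparov's element $\gamma$ for $GL_q(\R)$ back to $G$ (\cite{Ka,LG}). It factors through an algebra over $\Fr/K$, and it becomes $1$ over $\Fr/K$. It therefore becomes $1$ over $\underline EG$, which maps equivariantly to $\Fr/K$, and so it acts as the identity on $\Kt(G;A)$. This gives the first assertion. The second follows from (b), (d) and (\ref{eq:mor}), since every compact subgroup is conjugate into $K$.
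\end{proof}

\begin{definition}
A groupoid $\cL$ is \emph{of linear type}, with \emph{groups} $\Gamma_i$, if the following hold. Its unit space has a finite cover by invariant open sets $Y_i$, with a subordinate invariant partition of unity $\{t_i\}$. Each $\Gamma_i$ is a countable group of real matrices, and over $Y_i$ there is a $\Gamma_i$-bundle $\hat Y_i$ on which $\cL$ acts amenably.
\end{definition}

\begin{lemma}\label{lem:lin}
A groupoid of linear type has \textup{(I)}. It has \textup{(B)} if its groups have \textup{(B)}.
\end{lemma}
\begin{proof}
Let $X_i$ be a compact amenable $\Gamma_i$-space, as in (e). Consider the space of tuples $(y,(m_i))$, where $y\in\cL^0$ and $m_i$ is a positive measure of mass $t_i(y)$ on the fiber of $\hat Y_i\times_{\Gamma_i}X_i$ over $y$. Its anchor map is proper, and has a continuous section by convexity. Over $\{t_i>0\}$ it maps equivariantly to $\hat Y_i\times_{\Gamma_i}\mathrm{Prob}(X_i)$. The action on this last space is amenable, by (\ref{eq:mor}) and the amenability of the action of $\Gamma_i$ on $\mathrm{Prob}(X_i)$. So (c) gives (I).

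Suppose that the $\Gamma_i$ have (B), and let $N$ be weakly contractible. For finite $F\subset\Gamma_i$, the action on $\hat Y_i/F$ is amenable. By (a), (d) and (\ref{eq:mor}), the ideal of $N\rtimes_r\cL$ given by any invariant open subset of $Y_i$ has zero K-theory. The Mayer--Vietoris sequence now gives $K_*(N\rtimes_r\cL)=0$.
\end{proof}

\section{Concentrated measures and localization}

Let $\cQ$ be a compact metric space with an isometric right action of $K$. Let $\cE\subset\cQ\times\cQ$ be a closed, symmetric, invariant relation containing the diagonal. Powers of relations denote composites, and $\cE(Z)$ is the set of points related to a point of $Z$. A continuous map $\varphi$ from $\cQ$ to a Hilbert space is \emph{slow} if $|\varphi(a)-\varphi(b)|\le1$ for $(a,b)\in\cE$. A probability measure $\mu$ is \emph{$R$-concentrated} if every slow real function has variance at most $R^2$ under $\mu$. These measures form a weak$^*$-compact set.

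If $Z$ is compact and $U$ is an open neighborhood of $\cE^m(Z)$, then there is a \emph{cut-off of height $m$}: a slow function equal to $m$ on $Z$ and to $0$ off $U$. To construct it, put $Z_0=Z$ and choose compact neighborhoods $Z_{i+1}$ of $\cE(Z_i)$, so small that $Z_m\subset U$. Then add, for $0\le i<m$, Urysohn functions equal to $1$ on $\cE(Z_i)$ and supported in $Z_{i+1}$. Estimating the variance of a cut-off, and using inner regularity, we find that for an $R$-concentrated measure,
\begin{equation}\label{eq:join}
\mu(X),\mu(X')\ge\alpha\ \text{ and }\ m>R/\alpha\quad\Longrightarrow\quad \cE^m(X)\cap X'\neq\emptyset .
\end{equation}

\begin{proposition}\label{prop:loc}
Let $R\ge1$, let $k$ be a positive integer, and let $\cT_1,\dots,\cT_\ell$ be closed, symmetric, invariant relations on $\cQ$. Suppose that every $(R+2)$-concentrated measure gives mass greater than $1/k$ to a compact set $Z$ with $Z\times Z$ contained in some $\cT_\tau$. Let $\mathcal U$ be a family of open sets such that each set $\cE^m\cT_\tau^2(a)$, for $m\ge1$, $\tau\le\ell$ and $a\in\cQ$, lies in a member of $\mathcal U$.

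Then there are a finite subfamily $\mathcal U_0$, a finite-dimensional orthogonal representation $V$ of $K$, and a bounded, continuous, equivariant map $\Phi:\cQ\times V\to V$ such that for every $p\in V$:
\begin{enumerate}
\item[(i)] $|\Phi(a,p)-\Phi(b,p)|\le2$ for $(a,b)\in\cE$;
\item[(ii)] the set $\{a:|p-\Phi(a,p)|\le R\}$ lies in a member of $\mathcal U_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $m>(2R+2)\ell\sqrt k$. Let a prime denote the open $\epsilon$-neighborhood of a relation. By compactness, we can choose $\epsilon$ and $\mathcal U_0$ so that every set $(\cE^m)'\cT_\tau'\cT_\tau'(a)$ lies in a member of $\mathcal U_0$. We construct $V=V_1\oplus V_2$ and $\Phi=(\Phi_1,\Phi_2)$ in two stages. Both components will depend on $p$ only through its $V_1$-coordinate.

Let $\Sigma$ be the compact space of $k$-tuples in $\cQ$ in which no two entries are related by any $\cT'_\tau$. The first stage will ensure that, for $p\in V_1$,
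\begin{equation}\label{eq:stage}
X_p=\{a:|p-\Phi_1(a,p)|\le R\}\ \text{ contains no tuple from }\Sigma .
\end{equation}
If $\Sigma$ is empty, take $V_1=0$. Otherwise, let $\mathcal M$ be the closed convex hull of the uniform measures on the tuples in $\Sigma$. A set $Z$ as in the hypothesis has an open neighborhood containing at most one entry of each tuple. So no member of $\mathcal M$ is $(R+2)$-concentrated. Hence there are a finite partition of unity $\{\chi_j\}$ on $\mathcal M$ and slow real functions $\varphi_j$, with $\mathrm{Var}_\mu\varphi_j>(R+2)^2$ when $\chi_j(\mu)>0$. Define
\[ \varphi_\mu(a)\in\textstyle\bigoplus_jL^2(K),\qquad \varphi_\mu(a)(j,\kappa)=\chi_j(\mu\kappa)^{1/2}\varphi_j(a\kappa). \]
This is continuous and equivariant in $(\mu,a)$, it is slow in $a$, and its variance under $\mu$ exceeds $(R+2)^2$. Its range is compact. Projecting onto a finite-dimensional subrepresentation $V_0$, we may suppose that it takes values in a closed ball $B_0$ about $0$ in $V_0$, and has variance at least $(R+1)^2$.

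Let $V_1=V_0^N$, with $N$ large, and let $d\sigma$ be an invariant probability measure of full support on $\Sigma$. Given $p=(p_1,\dots,p_N)$, define measures $\mu_j\in\mathcal M$ and functions $r_j$ on $\cQ$ recursively, writing $r_j(\sigma)$ for the mean of $r_j$ over a tuple $\sigma$. The measure $\mu_j$ is the average of the uniform measures on the tuples, with weight proportional to
\[ \exp\Big(-N^{-1/2}\sum_{i<j}r_i(\sigma)\Big)\,d\sigma . \]
The function $r_j$ is $|\bar p_j-\varphi_{\mu_j}|^2$, where $\bar p_j$ is the point of $B_0$ nearest to $\sqrt N p_j$. Put
\[ \Phi_1(a,p)=N^{-1/2}\big(\varphi_{\mu_1}(a),\dots,\varphi_{\mu_N}(a)\big). \]
This map is bounded, continuous, equivariant and slow in $a$, and
$|p-\Phi_1(a,p)|^2\ge N^{-1}\sum_jr_j(a)$.

The $r_j$ are uniformly bounded and equicontinuous, independently of $N$ and $p$, and $\int r_j\,d\mu_j\ge(R+1)^2$. Each step therefore multiplies the total weight by at most $1-N^{-1/2}(R+1)^2+C/N$. After $N$ steps the total weight is at most $\exp(C-\sqrt N(R+1)^2)$. If a tuple from $\Sigma$ lay in $X_p$, then $N^{-1}\sum_j r_j\le R^2+1$ on a ball of fixed radius about it in $\Sigma$. The total weight would then be at least $c\exp(-\sqrt N(R^2+1))$, with $c>0$ fixed. This is impossible for large $N$, and (\ref{eq:stage}) follows.

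We turn to the second stage. Point masses are concentrated, so the $\cT_\tau$ cover the diagonal. By (\ref{eq:stage}), each $X_p$ is covered by the sets $\cT'_\tau(a_i)$ for some $a_1,\dots,a_k$. Choose compact sets $Z_{i\tau}\subset\cT'_\tau(a_i)$ whose interiors cover $X_p$. They also cover $X_{p'}$ for $p'$ near $p$. Since $X_p$ is empty for large $p$, there is a finite partition of unity $\{\chi_j\}$ on $V_1$, with one such system $Z^j_{i\tau}$ valid wherever $\chi_j>0$. Let $\varphi^j_{i\tau}$ be a cut-off of height $m$ for $Z^j_{i\tau}$ and its neighborhood $(\cE^m)'(Z^j_{i\tau})$. Define
\[ \Psi(a,p)(j,i,\tau,\kappa)=\big(\chi_j(p\kappa)/k\ell\big)^{1/2}\varphi^j_{i\tau}(a\kappa), \]
again an element of a finite sum of copies of $L^2(K)$. Let $\Phi_2$ be the projection of $\Psi$ onto a finite-dimensional subrepresentation $V_2$, chosen so that $|\Psi-\Phi_2|\le1$. It is slow in $a$, so (i) holds.

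Fix a point $a$ of the set in (ii). For some $\tau$, the triples $(j,i,\kappa)$ with $a\kappa\in Z^j_{i\tau}$ have mass at least $1/k\ell^2$ for the measure $\chi_j(p\kappa)\,d\kappa/k\ell$. Any other point $b$ of that set has $|\Psi(a,p)-\Psi(b,p)|\le2R+2$. By the choice of $m$, we must have $\varphi^j_{i\tau}(b\kappa)\ne0$ for one of these triples. Hence $b\in(\cE^m)'\cT'_\tau\cT'_\tau(a)$, and (ii) holds.
\end{proof}

\section{Concentrated measures on spaces of charts}

Let $B_t$ be the open ball of radius $t$ about $0$ in $\R^q$. In this section, $\cQ$ is a $C^1$-compact set of embeddings $\bar B_1\to M$, called \emph{charts}, and $S$ is a finite symmetric set of open bisections. A \emph{word} $w$ is a composite of elements of $S$. It acts on a chart by $w\phi=w\circ\phi$, when this is defined. We assume that every pair in $\cE$ has the form $(\phi,s\phi)$ with $s\in S$.

A chart $\phi_1$ and a number $r>0$ determine \emph{adapted coordinates}. We parametrize part of $M$ by $u\mapsto\phi_1(ru)$, and we read a chart $\phi$ as the map $u\mapsto r^{-1}\phi_1^{-1}\phi(ru)$.

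\begin{proposition}\label{prop:lie}
Let $\mu$ be $R$-concentrated for some $R$. Then there are adapted coordinates and a local Lie group $L$ with the following properties.
\begin{enumerate}
\item[(i)] The elements of $L$ are embeddings $\bar B_3\to\R^q$ that move points by at most $1/100$. The topology is that of uniform convergence, and the product agrees with composition wherever the latter is defined.
\item[(ii)] An element of $L$ is determined by its restriction to $B_2$.
\item[(iii)] Each element is a composite of four maps $\phi^{-1}\phi'$ with $\phi,\phi'\in\cQ$.
\item[(iv)] For every neighborhood $L_1$ of the identity, $\mu\{\phi:\phi|_{\bar B_3}\in L_1\}>0$.
\end{enumerate}
\end{proposition}

The proof uses only the following consequence of (\ref{eq:join}).
\begin{itemize}
\item[($*$)] For each $\alpha>0$ there is an $m$ such that, for any two Borel sets of measure at least $\alpha$, some word of length at most $m$ takes a point of the first into the second.
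\end{itemize}
This property passes to the normalized restriction of $\mu$ to any set of positive measure. For a word $w$, let $\mu_w$ be the largest measure on $\{\phi:w\phi\in\cQ\}$ with $\mu_w\le\mu$ and $w_*\mu_w\le\mu$. Norms of measures are total variation norms.

\begin{lemma}\label{lem:poin}
Assume \textup{($*$)}, and let $\alpha>0$. There are $m$ and $C$ such that every measurable family $\{\nu_\phi\}$ of probability measures on a standard Borel space satisfies
\[ \iint\|\nu_\phi-\nu_{\phi'}\|\,d\mu\,d\mu\le\alpha+C\sum_{|w|\le m}\int\|\nu_{w\phi}-\nu_\phi\|\,d\mu_w . \]
\end{lemma}
\begin{proof}
By the Lebesgue decomposition, we can discard a null set so that $d\mu_w/d\mu>0$ at $\phi$ whenever both $\phi$ and $w\phi$ remain. Take $m$ from ($*$). If $X$ and its complement have measure at least $2\alpha$, then the points of $X$ that some word of length at most $m$ takes to the complement have measure at least $\alpha$. By absolute continuity, $\sum_w\mu_w(X\setminus w^{-1}X)$ is then bounded below. So for all $X$,
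\[ \mu(X)(1-\mu(X))\le2\alpha+C\sum_{|w|\le m}\mu_w(X\setminus w^{-1}X). \]
By passing to finite partitions and using monotone convergence, we may suppose that the $\nu_\phi$ live on a finite set $I$. We use correlated sampling (\cite{KT}). Take independent uniform points $(i_n,t_n)$ of $I\times[0,1]$ and independent random signs $\varepsilon_n$. Let $n(\phi)$ be the first $n$ with $t_n\le\nu_\phi(i_n)$, and let $X=\{\phi:\varepsilon_{n(\phi)}=1\}$. The probability that $\phi\in X$ and $\phi'\notin X$ lies between $\frac18\|\nu_\phi-\nu_{\phi'}\|$ and $\frac14\|\nu_\phi-\nu_{\phi'}\|$. Taking expectations gives the lemma, with $16\alpha$ in place of $\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lie}]
Restrict $\mu$ to a small $C^1$-neighborhood of a chart in its support, and use that chart for coordinates. We may then assume that, for $\phi\in\operatorname{supp}\mu$, the map $\phi-\id$ has supremum norm and Lipschitz constant at most $10^{-4}$ on $B_{9/10}$.

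\emph{Step 1: the picture seen from a chart.} Let $0<r\le1/10$, let $y$ be a finite tuple of points of $\bar B_r$, and let $\delta\ge0$ be small. Put $D=\bar B_{4r}$. A bar over a measure denotes its image under restriction to $D$. A bar over a function denotes its conditional expectation given $\phi|_D$. Using the maximum norm on tuples, let
\[ \mathcal N(\phi)=\{\psi\in C(D,\R^q):|\phi^{-1}\psi(y)-y|\le\delta\}. \]
Let $\lambda_\phi$ be $\bar\mu$ conditioned on $\mathcal N(\phi)$; for $\delta=0$ this means disintegration over $\psi(y)$. Let $\nu_\phi$ be the image of $\lambda_\phi$ under $\psi\mapsto\phi^{-1}\psi$.

We have $(w\phi)^{-1}(w\psi)=\phi^{-1}\psi$. So this construction gives the same result for $\mu_w$ at $\phi$ as for $w_*\mu_w$ at $w\phi$. Replacing $\mu$ by $f\mu$ changes $\lambda_\phi$ in norm by at most $2\bar f(\phi)^{-1}\int|\bar f-\bar f(\phi)|\,d\lambda_\phi$. Also, $\lambda_\phi$ depends only on $\phi|_D$. Lemma~\ref{lem:poin} now gives
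\begin{equation}\label{eq:scen}
\iint\|\nu_\phi-\nu_{\phi'}\|\,d\mu\,d\mu\le\alpha+2C\sum_f\iint|\bar f(\psi)-\bar f(\phi)|\,d\lambda_\phi(\psi)\,d\mu(\phi).
\end{equation}
Here $f$ runs through the densities of $\mu_w$ and $w_*\mu_w$ for $|w|\le m$. This finite list and the constant $C$ do not depend on $r$, $y$ or $\delta$.

\emph{Step 2: reduction to finite dimension.} Take $\delta=0$ and $\alpha=10^{-6}$. The conditional expectations of $f$ given $\phi|_{\bar B_t}$ converge in $L^1$ as $t\downarrow0$. So for small $r$, those for $t=4r$ and $t=r$ are close. For a sufficiently dense $y$, the latter is close to the conditional expectation given $\phi(y)$. Thus we can fix $r$ and $y$ making the right side of (\ref{eq:scen}) at most $10^{-5}$.

There is then a probability measure $\nu$ such that the \emph{good} charts, those with $\|\nu_\phi-\nu\|\le1/100$, have measure at least $0.999$. On a set of fibers of $\phi\mapsto\phi(y)$ of positive measure, their conditional measure is at least $0.99$. We claim that the good charts in such a fiber all agree on $D$.

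If not, let $\Delta>0$ be the diameter of this set of charts in $C(D,\R^q)$. Choose two of them, $\phi$ and $\phi'$, and $x\in D$, with $|\phi'(x)-\phi(x)|\ge0.9\Delta$. Put $g=\phi'\phi^{-1}$. Since $\lambda_\phi=\lambda_{\phi'}$, the law $\omega$ of $\psi(x)$ under $\lambda_\phi$ satisfies $\|g_*\omega-\omega\|\le1/50$. It gives mass at least $0.99$ to the closed ball of radius $\Delta$ about $\phi(x)$. But $g-\id$ has Lipschitz constant below $10^{-3}$, so $g^3$ moves this ball off itself. This contradicts $\|g^3_*\omega-\omega\|\le3/50$, and proves the claim.

Restrict $\mu$ once more, to a compact set of such good charts. We may now assume that $\phi(y)$ determines $\phi|_D$ for $\phi\in\operatorname{supp}\mu$. By compactness, it does so continuously.

\emph{Step 3: an approximate subgroup.} Let $\omega$ now be the law of $\phi(y)$ in $\R^d$, where $d=q|y|$, and let $\delta>0$. The condition $\psi\in\mathcal N(\phi)$ is implied by $|\psi(y)-\phi(y)|\le\delta/2$, and it implies $|\psi(y)-\phi(y)|\le2\delta$. So the density of $\int\lambda_\phi\,d\mu$ with respect to $\bar\mu$ is, at $\psi$, at most
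\[ \int_{|\xi-\psi(y)|\le2\delta}\omega\big(\bar B(\xi,\delta/2)\big)^{-1}d\omega(\xi). \]
Covering the ball by sets of diameter $\delta/2$ bounds this by a constant depending only on $d$. Each $\bar f$ is now a function of $\phi(y)$. Approximating it in $L^1(\omega)$ by continuous functions shows that the sum in (\ref{eq:scen}) tends to $0$ with $\delta$. As $\alpha$ is arbitrary, so does the left side.

Given $\eta>0$, it follows that for all small $\delta$ there is a set $T$ of measure at least $1/2$ on which $\|\nu_\phi-\nu_{\phi'}\|\le\eta$. Partition $\R^d$ into cubes $I$ of diameter $\delta/1000$. Their closed $2\delta$-neighborhoods $I^+$ overlap boundedly. So there are a constant $c=c(d)\in(0,1)$, a cube $I$ and a compact set $Q\subset T\cap\operatorname{supp}\mu$ lying over $I$, with $\mu(Q)\ge c\,\omega(I^+)>0$. Thus
\begin{equation}\label{eq:mass}
\mu(Q)\le\bar\mu(\mathcal N(\phi))\le\mu(Q)/c\qquad(\phi\in Q).
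\end{equation}
Take $\eta=c^{25}/100$. Let $J=\{\phi^{-1}\phi':\phi,\phi'\in Q\}$. Composites of at most $25$ elements of $J$ are defined on $B_{1/2}$ and move $y$ by less than $\delta$. Take $\delta$ so small that the elements of $J$ move the points of $D$ by at most $r/1000$.

Fix $\phi_1$ in the support of $\mu|_Q$, and put $\nu=\nu_{\phi_1}$ and $E_0=(\phi_1^{-1}Q)|_D$. Then $\nu(E_0)\ge c$. Let $h=\phi^{-1}\phi'\in J$, and let $E$ be compact with $E,hE\subset\mathcal N(\id)$. Then
\[ \nu_\phi(hE)\,\bar\mu(\mathcal N(\phi))=\bar\mu(\phi'E)=\nu_{\phi'}(E)\,\bar\mu(\mathcal N(\phi')). \]
With (\ref{eq:mass}), this gives $\nu(hE)\ge c\,\nu(E)-2\eta$. By induction,
\begin{equation}\label{eq:big}
\nu(gE_0)\ge c^{25}/2\qquad(g\in J^{24}).
\end{equation}

\emph{Step 4: the local group.} Suppose that $g\in J^{24}$ is the identity on $B_{2r}$. The measure $\nu$ is carried by $(\phi_1^{-1}\operatorname{supp}\mu)|_D$. This set contains $E_0$, and evaluation at $y$ is injective on it. By (\ref{eq:big}) it contains $ge$ for some $e\in E_0$. Since $ge(y)=e(y)$, we get $ge=e$ on $D$, and so $g$ is the identity on $B_{3.9r}$. Consequently, two elements of $J^{12}$ that agree on $B_{2r}$ agree on $B_{3.9r}$.

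Let $J_m$ be the compact set of restrictions to $\bar B_{3r}$ of the elements of $J^m$. By what was just proved, composition and inversion descend to continuous operations on these sets, for total length at most $12$.

We now use Ruzsa's covering argument. Choose a maximal set $F\subset J^8$ for which the sets $fE_0$, $f\in F$, are disjoint. It is finite by (\ref{eq:big}), and maximality gives $J_8\subset FJ_2$. Those of the compact sets $fJ_2$ that contain the identity lie in $J_4$, while the others miss a neighborhood of it. So the identity has a symmetric open neighborhood $L$ in $J_8$ with $L\subset J_4$. With the product defined whenever it lies in $L$, this is a locally compact local group.

It has no nontrivial subgroup. Indeed, suppose that all the powers $g^n$ lie in $L$, and let $x\in B_{2r}$. Each $g^n-\id$ has Lipschitz constant below $1/100$. So $g^{n+1}(x)-g^n(x)$ differs from $g(x)-x$ by at most $|g(x)-x|/100$. The sequence $g^n(x)$ is bounded, so $g(x)=x$.

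By Goldbring's theorem \cite{Go}, a locally compact local group without small subgroups restricts to a local Lie group. Shrink $L$ accordingly, and pass to the coordinates adapted to $\phi_1$ and $r$. Properties (i)--(iii) have been established. Property (iv) holds because $\phi_1$ is in the support of $\mu|_Q$.
\end{proof}

\section{Groupoids of truncated charts}

We refer to the setting of Theorem~\ref{thm:one} as Case I, and to that of Theorem~\ref{thm:an} as Case II. Regard a frame at $x\in M$ as an affine map $\theta:\R^q\to M$ with $\theta(0)=x$. Put $\tilde\cG=G\ltimes\Fr$ and $\cG=G\ltimes(\Fr/K)$. If $\gamma\in\tilde\cG$ goes from $\theta$ to $\theta'$ and lies over $g\in G$, put
\[ \gamma_\lambda(u)=\lambda^{-1}(\theta'^{-1}g\theta)(\lambda u)\quad(\lambda>0),\qquad\gamma_0=\id . \]
This is a germ at $0$, tangent to the identity, and it is multiplicative in $\gamma$.

We next choose a Hilbert space $H$ of maps that vanish at $0$ together with their first derivatives, and we define the \emph{$n$-data} of a map.
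\begin{itemize}
\item In Case I, $H$ consists of such functions in the Sobolev space $H^2[-1,1]$. The $n$-data are the values and first derivatives at the points $j/n$, $|j|\le n$.
\item In Case II, $H$ consists of such holomorphic maps from the unit ball of $\C^q$ to $\C^q$ that are real on real points and have finite Sobolev $H^{q+2}$-norm. The $n$-data are the $n$-jet at $0$.
\end{itemize}
In both cases $H$ embeds compactly in $C^1$, and $K$ acts on it orthogonally by conjugation. Fix $\rho>0$ such that $\|f\|\le\rho$ implies $\|f\|_{C^1}\le1/10$. Let $H_n$ be the orthogonal complement of the maps with zero $n$-data. It is finite-dimensional, and we identify it with the space of $n$-data. Let $O_n$ be its open ball of radius $\rho$.

For $z\in O_n$, let $\gamma_\lambda z\in H_n$ be the $n$-data of $\gamma_\lambda\circ(\id+z)-\id$. In Case II this is always defined. In Case I it is defined when $\gamma_\lambda$ continues over the interval $(\id+z)[-1,1]$. Continuations are unique and monotone, and the end points of this interval are among the data. So in both cases we obtain a partial action on $O_n$, with open domain.

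Given a representation $V$ of $K$, let $\tilde\cH_\lambda$ be the following \'etale groupoid. Its objects are the triples $e=(\theta,z,p)\in\Fr\times O_n\times V$. It has an arrow over $\gamma$ from $(\theta,z,p)$ to $(\theta',\gamma_\lambda z,p)$ whenever $\gamma_\lambda z$ is defined and lies in $O_n$. Put $\cH_\lambda=\tilde\cH_\lambda/K$. The projection $\pi:\cH_\lambda\to\cG$ is injective on source fibers.

Now fix $R\ge4$ and a compact, symmetric, $K$-invariant set $C\subset\tilde\cG$ that contains the sources of its elements. Cover the image of $C$ in $G$ by a finite symmetric set $S$ of relatively compact open bisections, each of which extends to a bisection over a neighborhood of the closure of its domain. These extensions are understood when we pass to limits. As $\lambda\to0$, the maps $\gamma_\lambda$, $\gamma\in C$, tend uniformly to the identity, with all derivatives, on the ball of radius $2$ (the complex ball in Case II). By the standard composition estimate in Sobolev algebras, we can fix $\lambda$ such that
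\begin{equation}\label{eq:small}
\|\gamma_{\lambda'}\circ(\id+f)-(\id+f)\|\le\rho/R\qquad(\gamma\in C,\ \lambda'\le\lambda,\ \|f\|\le\rho).
\end{equation}
We also require that each $\gamma\in C$, with source $\theta$, lies over a bisection in $S$ defined on $\theta(B_{2\lambda})$.

Let $\cQ$ be the set of charts $u\mapsto\theta(\lambda(u+f(u)))$, where $\theta$ is a unit in $C$ and $\|f\|\le\rho$. It is compact in $C^1$, a chart determines its pair $(\theta,f)$, and $K$ acts by composition on the right. Let $\cE$ relate $(\theta,f)$ to $(\theta',f')$ if $\id+f'=\gamma_\lambda\circ(\id+f)$ for some $\gamma\in C$ from $\theta$ to $\theta'$. Sections 3 and 4 apply to $(\cQ,\cE)$. For an object $e=(\theta,z,p)$ with $\theta\in C$, let $\phi_e$ be the chart given by $(\theta,z)$.

If $\|z\|\le\rho/2$, then by (\ref{eq:small}) each $\gamma\in C$ with source $\theta$ lifts to an arrow $e\to e'$. Moreover, there is an $s\in S$ such that
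\begin{equation}\label{eq:edge}
(\phi_e,s\phi_e)\in\cE,\quad\text{and $s\phi_e$ and $\phi_{e'}$ have the same $n$-data.}
\end{equation}
By compactness, two charts in $\cQ$ with the same $n$-data are uniformly close when $n$ is large.

\begin{lemma}\label{lem:groups}
Let $L$ be given by Proposition~\ref{prop:lie}, and let $\fl$ be its Lie algebra. Near the identity, $L$ has an injective local homomorphism $\iota$ into a real matrix group.
\begin{enumerate}
\item[(i)] In Case I, we can take this group to be a product of copies of $SL_2(\R)$.
\item[(ii)] In Case II, $\fl$ is a Lie algebra of analytic vector fields on $B_3$, on which $L$ acts by the adjoint representation.
\item[(iii)] In the setting of Theorem~\ref{thm:an}\textup{(ii)}, let $L'$ be the closed local subgroup preserving the given structure. Then the simple factors of a Levi subalgebra of its Lie algebra are among $\mathfrak{sl}_2(\R)$, $\mathfrak{so}_3$ and $\mathfrak{sl}_2(\C)$.
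\end{enumerate}
\end{lemma}
\begin{proof}
The existence of $\iota$ is Ado's theorem.

In Case I, the stabilizer of $x\in B_2$ has a Lie algebra of codimension at most one, by invariance of domain. Let $\mathfrak i_x$ be the largest ideal of $\fl$ that it contains. By Lie's classification (see \cite{Hof}), $\fl/\mathfrak i_x$ embeds in $\mathfrak{sl}_2(\R)$. The $\mathfrak i_x$ have zero intersection by Proposition~\ref{prop:lie}(ii), and so finitely many of them do.

In Case II, Proposition~\ref{prop:lie}(iii) shows that the elements of $L$ extend to uniformly bounded holomorphic maps on a fixed complex neighborhood of $\bar B_3$. A continuous local action of a Lie group by holomorphic maps is generated by holomorphic vector fields (\cite[Ch.~V]{MZ}). This gives (ii).

The only other simple Lie algebra of analytic vector fields in the plane is $\mathfrak{sl}_3(\R)$, acting projectively near a generic point (\cite{GKO}). That action preserves no conformal structure and no area form. This gives (iii).
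\end{proof}

For each such $L$, fix a compact symmetric neighborhood $L_0$ of the identity. Take it so small that $L_0^{10}$ is defined and lies in an exponential neighborhood within the domain of $\iota$. In the situation of (iii), we also require $L'\cap L_0^{10}$ to lie in an exponential neighborhood of $L'$.

In the adapted coordinates, let $\mathcal W$ be the set of charts in $\cQ$ that are within $1/50$ of an element of $K$ on $\bar B_3$. Define
\[ \cT_L=\{(\phi,\phi')\in\mathcal W\times\mathcal W:\ \phi'=l\phi\text{ on }\bar B_{2.5}\text{ for some }l\in L_0\}. \]
This relation is closed, symmetric and $K$-invariant.

\begin{lemma}\label{lem:unif}
There are finitely many relations $\cT_L$ and an integer $k$ that satisfy the first hypothesis of Proposition~\ref{prop:loc}.
\end{lemma}
\begin{proof}
By compactness, it suffices to treat the $(R+2)$-concentrated measures $\mu'$ near a given one, $\mu$. Take $L$ from Proposition~\ref{prop:lie} for $\mu$, and a compact symmetric neighborhood $L_1$ of the identity with $L_1^3\subset L_0$. Let $Q'=\{\phi\in\cQ:\phi|_{\bar B_3}\in L_1\}$ and $\alpha=\mu(Q')/4$. Fix $m>(R+2)/\alpha$.

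A sufficiently small compact neighborhood $U\subset\mathcal W$ of $Q'$ has two properties, both obtained by passing to a limit as $U$ shrinks. First, a word of length at most $m$ that takes a point of $U$ into $U$ also takes a point of $Q'$ into $Q'$. It therefore agrees on $B_{2.9}$ with an element of $L_1^2$. Second, if $\phi,\phi'\in U$, $l\in L_1^6$ and $\phi'=l\phi$ on $\bar B_{2.5}$, then $l\in L_1^3$. For in the limit $l\in L_1^2$, by Proposition~\ref{prop:lie}(ii).

By the second property, the condition that $\phi'\in L_1^3\phi$ on $\bar B_{2.5}$ is a closed equivalence relation on $U$. It is contained in $\cT_L$. By the first, $\cE^m$ does not join different classes. For $\mu'$ near $\mu$ we have $\mu'(U)>3\alpha$. If every class had mass at most $\alpha$, we could split $U$ into two saturated Borel sets of mass at least $\alpha$, contrary to (\ref{eq:join}). So some class has mass greater than $\alpha$.
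\end{proof}

Fix one of these relations, a chart $\psi$ and an integer $m$, and put $Z=\cT_L^2(\psi)$. Given $\epsilon>0$, a \emph{gauge} at $\phi\in\cQ$ is a word $w$ of length at most $m$ such that $w\phi$ is at uniform distance less than $\epsilon$ from $Z$. The set $U$ of charts that have a gauge is an open neighborhood of $\cE^m(Z)$.

\begin{lemma}\label{lem:coc}
If $\epsilon$ is small enough, the following holds for all large $n$. Let $h:e\to e'$ be a product of lifts of elements of $C$, such that all the objects visited have $\|z\|\le\rho/2$ and have their charts in $U$. Let $g$ be the image of $h$ in $G$, and let $w,w'$ be gauges at $\phi_e,\phi_{e'}$. Then the arrow $w'gw^{-1}$ continues over $B_{2.2}$, where it coincides with a unique element $c(w',h,w)$ of $L_0^5$.
\end{lemma}
\begin{proof}
Any two charts in $Z$ differ on $\bar B_{2.5}$ by an element of $L_0^4$. First let $h$ be a single lift, with $s$ as in (\ref{eq:edge}). There are finitely many triples $(w',s,w)$. If one of them occurs for arbitrarily small $\epsilon$ and large $n$, then in the limit $w'sw^{-1}$ takes a chart of $Z$ into $Z$. It then agrees on $B_{2.4}$ with an element of $L_0^4$. So for suitable $\epsilon$ and $n$, this is true of every triple that occurs.

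Now use induction on the number of factors. Appending one factor to a product for which the lemma holds, we find that $w'gw^{-1}$ continues over $B_{2.2}$ as an element $l$ of $L_0^9$. By the definition of $\tilde\cH_\lambda$, the maps $lw\phi_e$ and $w'\phi_{e'}$ have the same $n$-data within $\bar B_{2.1}$.

We claim that this last condition forces $l\in L_0^5$ once $\epsilon$ is small and $n$ is large. The claim does not involve the number of factors, so it completes the induction. If it failed, a limit would give $l\in L_0^9$, outside the interior of $L_0^5$, and $\phi,\phi'\in Z$ with $l\phi=\phi'$ on $\bar B_{2.1}$. Here we use the density of the marked points in Case I, and Montel's theorem and analyticity in Case II. Since $\phi(\bar B_{2.1})\supset B_2$, Proposition~\ref{prop:lie}(ii) gives $l\in L_0^4$, a contradiction.
\end{proof}

Apply Proposition~\ref{prop:loc} to the family $\mathcal U$ of all the sets $U$ so obtained. This gives $\mathcal U_0$, $V$ and $\Phi$. Choose $n$ so large that Lemma~\ref{lem:coc} holds for each member of $\mathcal U_0$. Require also that $\Phi(\cdot,p)$ differs by at most $1$ on charts with the same $n$-data, for $|p|\le R+\sup|\Phi|$.

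We may enlarge $V$ by a summand that $\Phi$ ignores. Adding a copy of $H_n\oplus V\oplus\R$, we arrange that $E=H_n\oplus V$ is the sum of a trivial line and a complex representation of $K$. Extend $e\mapsto\Phi(\phi_e,p)$ to a bounded, continuous, equivariant map $\Phi(e)$ defined on all objects, and put
\[ F_t(e)=\big(2z/\rho,\ (p-t\Phi(e))/R\big)\in E\qquad(0\le t\le1). \]
By (\ref{eq:small}) and (\ref{eq:edge}), if $|F_t(e)|\le1$, then each $\gamma\in C$ with source $\theta$ lifts to an arrow $e\to e'$, and
\begin{equation}\label{eq:slow}
|F_t(e')-F_t(e)|\le5/R .
\end{equation}
For $t=0$, the same is true in $\tilde\cH_{\lambda'}$ for all $\lambda'\le\lambda$.

Let $\tilde\cL$ be the open subgroupoid of $\tilde\cH_\lambda$ generated by the arrows that lie over the interior of $C$ and have both ends in $\{|F_1|<1\}$. Put $\cL=\tilde\cL/K$.

\begin{proposition}\label{prop:type}
The groupoid $\cL$ is of linear type. In the settings of Theorem~\ref{thm:one} and Theorem~\ref{thm:an}\textup{(ii)}, its groups can be chosen to have \textup{(B)}.
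\end{proposition}
\begin{proof}
The coordinate $p$ gives an invariant map $\cL^0\to V/K$ with relatively compact image. So it suffices to construct a bundle over a neighborhood of each orbit $p_0K$. Let $K_0$ be the stabilizer of $p_0$, and let $\tilde\cL_0$ be the part of $\tilde\cL$ over a small slice at $p_0$. The part of $\cL$ in question is $\tilde\cL_0/K_0$. By Proposition~\ref{prop:loc}(ii) and compactness, the charts of all the objects of $\tilde\cL_0$ lie in a single $U\in\mathcal U_0$.

The sets on which a given word is a gauge form an open cover of these objects. The elements $\iota(c(w',h,w))$ of Lemma~\ref{lem:coc} form a locally constant cocycle for this cover, with values in a finitely generated matrix group $\Gamma'$. They define a $\Gamma'$-bundle $\hat Y'$ over $\tilde\cL_0$. An arrow $h$ that takes a point of one sheet of $\hat Y'$ into the same sheet has $c(w,h,w)=1$. Its germ is then trivial, so $h$ is a unit. Thus $\tilde\cL_0\ltimes\hat Y'$ is trivial over each sheet, and hence is amenable.

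In Case I, put $\Gamma=\Gamma'$ and $\hat Y=\hat Y'$. In Case II, let $\Gamma$ be the image of $\Gamma'$ under the adjoint representation on $\fl$, and let $\hat Y$ be the associated $\Gamma$-bundle. The kernel of $\Gamma'\to\Gamma$ is central, so the action on $\hat Y$ is still amenable.

The action of the identity component $K_0^\circ$ lifts to $\hat Y$. In Case I this component is trivial. In Case II, a point of $\hat Y$ over $e$, given by a gauge $w$ and $a\in\Gamma$, defines a linear map $X\mapsto w^*(aX)$ from $\fl$ to the germs of vector fields at $\phi_e(0)$. By analyticity, different points over $e$ define different maps. Along an orbit of $K_0$ the point $\phi_e(0)$ is fixed, and these maps are locally constant. So $\hat Y$ has no monodromy along the orbits, and the action lifts. By uniqueness of path lifting, it commutes with $\Gamma$ and with $\tilde\cL_0$.

So $\hat Y/K_0^\circ$ is a $\Gamma$-bundle over $\tilde\cL_0/K_0^\circ$. The action on it is amenable, since $K_0^\circ$ is compact. Induce it along the finite covering with group $F=K_0/K_0^\circ$. We obtain a bundle over $\tilde\cL_0/K_0$ with the linear structure group $\Gamma^F\rtimes F$. Its total space maps equivariantly to $\hat Y/K_0^\circ$, so the action on it is amenable. This proves the first assertion.

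In Case I, $\Gamma^F\rtimes F$ is a-T-menable, by Lemma~\ref{lem:groups}(i) and (e). In the setting of Theorem~\ref{thm:an}(ii), the cocycle $c$ takes values in $L'$, which we use in place of $L$. By Lemma~\ref{lem:groups}(iii) and (e), $\Gamma^F\rtimes F$ then has a solvable normal subgroup with a-T-menable quotient. Such a group has (B), by (a), (d) and (\ref{eq:mor}).
\end{proof}

\section{The index map and the completion of the proofs}

Keep the data of the last section. Let $\cH$ be the family of groupoids over $[0,2]$ whose fiber at $t$ is $\cH_{\min(t,1)\lambda}$. On this fiber, let $F$ be $F_{\max(t-1,0)}$. Then (\ref{eq:slow}) holds throughout $\cH$. The fiber at $t=2$ contains $\cL$ as an open subgroupoid. The fiber at $t=0$ is the groupoid of the linear action of $\cG$ on $\Fr\times_K\Omega$, where $\Omega=O_n\times V\subset E$.

Let $\Lambda$ be the spinor representation of $K$ for $E$, with Clifford multiplication $\mathbf c$ satisfying $\mathbf c(v)^*=\mathbf c(v)$ and $\mathbf c(v)^2=|v|^2$. Representations of $K$ will be identified with the associated $\cG$-bundles. For a $\cG$-algebra $A$, put $A'=\pi^*(A\otimes\operatorname{End}\Lambda)$.

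\begin{proposition}\label{prop:index}
There are homomorphisms
\[ \operatorname{ind}_t:K_*(A'\rtimes_r\cH|_t)\to K_{*+1}(A\rtimes_r\cG), \]
natural for equivariant $^*$-homomorphisms, with the following properties. For $x\in K_*(A'\rtimes_r\cH)$, the class $\operatorname{ind}_t(x|_t)$ is independent of $t$. The map $\operatorname{ind}_0$ is induced by the $K$-equivariant Dirac class of $\Omega$.
\end{proposition}
\begin{proof}
We follow \cite{HS}. There is a $K$-equivariant trivialization of $T^*\Omega$, with fiber coordinates $\xi=(\xi',\xi'')\in E$, in which all the maps $(z,p)\mapsto(\gamma_{\lambda'}z,p)$ act by shears
\[ (\xi',\xi'')\mapsto(\xi'+a(z)\xi'',\ \xi''). \]
In Case II, $H_n$ is the group of $n$-jets tangent to the identity, and the maps are left translations. We use a left invariant coframe, and there is no $\xi'$. In Case I, let $x,x'$ be the value and the derivative of $\id+z$ at a nonzero marked point. A diffeomorphism $s$ sends $(x,x')$ to $(s(x),s'(x)x')$. It preserves $dx/x'$, and changes $dx'/x'$ by a multiple of $dx/x'$. Let $\xi'$ be the coefficients of the forms $dx/x'$, and let $\xi''$ be those of the forms $dx'/x'$. In both cases the $V$-directions are included in $\xi''$.

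With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, put
\[ v(\xi)=\big(\langle\xi\rangle^{-1/4}\xi',\ \xi''\big),\qquad\sigma=\mathbf c(v)/\langle v\rangle . \]
Since $\langle v\rangle\ge\langle\xi\rangle^{3/4}$, the symbol $\sigma$ lies in the H\"ormander class $S^0_{3/4,1/4}$, whose calculus is invariant under diffeomorphisms. A shear changes $v$ by $O(\langle\xi\rangle^{-1/4}|\xi''|)$, and so changes $\sigma$ by $O(\langle\xi\rangle^{-1/4})$. Let $T$ be a bounded, self-adjoint, $K$-invariant operator on the half-densities $\mathfrak H=L^2(\Omega,\Lambda)$ that is given by $\sigma$ up to locally compact operators. Then $T^2-1$ is locally compact. Further, $T$ commutes modulo compact operators with every compactly supported weighted composition operator given by one of our maps. The symbol estimates are uniform over $C^\infty$-compact families of maps, so these commutators vary continuously in norm.

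Let $C_c(\cH,A')$ act by weighted composition operators on the Hilbert module
\[ C\big([0,2],\ (\mathfrak H\otimes\Lambda\otimes A)\rtimes_r\cG\big). \]
This action is bounded for the reduced norm. To see this, fix $t$ and localize at the regular representation of $\cG$ at a unit $y$. We get the representation of $\cH|_t$ associated with its action on $\cG_y\times\Omega$. That action is free, and each orbit meets each copy of $\Omega$ at most once. So it has a Borel fundamental domain, and the representation is a direct integral of regular representations.

Therefore $T$ defines an odd Kasparov module from $A'\rtimes_r\cH$ to $C([0,2],A\rtimes_r\cG)$. Its fibers give the maps $\operatorname{ind}_t$, and naturality and independence of $t$ follow. At $t=0$ only the action of $K$ is involved. Deform the exponent $1/4$ to $0$, and deform the coframe to a constant one by contracting $\Omega$ to its center. This identifies the class of $T$ with the Dirac class.
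\end{proof}

\begin{proposition}\label{prop:red}
If the groupoids $\cL$ have \textup{(I)} for all $C$ and $R$, then so has $\cG$. The same is true for \textup{(B)}.
\end{proposition}
\begin{proof}
Make the construction for $R=i\ge4$ and $C=C_i$, where the interiors of the $C_i$ increase to $\tilde\cG$. We mark the resulting objects with the index $i$. For $a\in C_c(\cG,A)$ and $f\in C_c(-1,1)$, define a section on $\cH_i$ by
\[ \beta_i(a\otimes f)(h)=a(\pi h)\otimes f\big(\mathbf c(F(e))\big),\qquad e\text{ the source of }h . \]
For large $i$, the support of $a$ lies under the interior of $C_i$. The section is then compactly supported, and its restriction to $t=2$ is supported in $\cL_i$.

Since $\pi$ is injective on source fibers, a regular representation of $\cH_i$ sends $\beta_i(a\otimes f)$ to a compression of a regular representation of $a$, multiplied by a diagonal operator. So
\[ \|\beta_i(a\otimes f)\|_r\le\|a\|_r\|f\|_\infty . \]
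The elements of $C_i$ lift wherever $|F|\le1$, and (\ref{eq:slow}) holds. Clifford multiplication is isometric, so $f(\mathbf c(F))$ varies by $o(1)$ along these lifts, whatever the dimension of $E$. The support of $\beta_i(a\otimes f)$ is covered by a number of bisections that is independent of $i$. Hence the $\beta_i$ asymptotically preserve products and adjoints, and they define a $^*$-homomorphism
\[ (A\rtimes_r\cG)\otimes C_0(-1,1)\to\prod_iA'\rtimes_r\cH_i\Big/\bigoplus_iA'\rtimes_r\cH_i . \]
Its restriction to $t=2$ takes values in the corresponding algebra for the $\cL_i$.

Lifting projections and unitaries, we see that a class $x\in K_*(A\rtimes_r\cG)$ gives classes $x_i\in K_{*+1}(A'\rtimes_r\cL_i)$. The sequence $(x_i)$ is determined up to finitely many terms, and it is natural in $A$. Let $j_i$ be the composite of $\operatorname{ind}_2$ with the map induced by the inclusion of $\cL_i$. At $t=0$, $\beta_i$ is exactly the homomorphism induced by the equivariant Bott class of $\Omega$. By Proposition~\ref{prop:index} and equivariant Bott periodicity,
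\begin{equation}\label{eq:back}
j_i(x_i)=x\quad\text{for all large }i .
\end{equation}

Now let $\varphi:P\to A$ be as in (b). By Lemma~\ref{lem:pull}, it induces the assembly map of each $\cL_i$, as well as that of $\cG$. Suppose that the $\cL_i$ have (I), and that $x\in K_*(P\rtimes_r\cG)$ has $\varphi_*x=0$. Then $\varphi_*x_i=0$ for large $i$. So $x_i=0$, and $x=0$ by (\ref{eq:back}). Suppose that the $\cL_i$ have (B), and let $x\in K_*(A\rtimes_r\cG)$. Take $i$ large and write $x_i=\varphi_*x'$. Then $x=j_i(\varphi_*x')=\varphi_*(j_ix')$, so $x$ is in the range of the assembly map.
\end{proof}

The two theorems now follow. By Proposition~\ref{prop:type} and Lemma~\ref{lem:lin}, every groupoid $\cL$ has (I). By Proposition~\ref{prop:red} and Lemma~\ref{lem:frame}, so has $G$, and this proves Theorem~\ref{thm:an}(i). In the settings of Theorem~\ref{thm:one} and Theorem~\ref{thm:an}(ii), the groups of $\cL$ have (B) by Proposition~\ref{prop:type}, and $GL_q(\R)$ has (B) because it is a-T-menable for $q\le2$. In Theorem~\ref{thm:an}(iii), both of these facts are assumed. In each case Lemma~\ref{lem:lin}, Proposition~\ref{prop:red} and Lemma~\ref{lem:frame} show in turn that $\cL$, $\cG$ and $G$ have (B).

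\begin{thebibliography}{99}
\bibitem{AR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monogr. Enseign. Math. 36, Geneva, 2000.
\bibitem{BC} P. Baum and A. Connes, \emph{Geometric K-theory for Lie groups and foliations}, Enseign. Math. 46 (2000), 3--42 (preprint, 1982).
\bibitem{Bl} D. Blackwell, \emph{An analog of the minimax theorem for vector payoffs}, Pacific J. Math. 6 (1956), 1--8.
\bibitem{BP} C. B\"onicke and V. Proietti, \emph{Categorical approach to the Baum--Connes conjecture for \'etale groupoids}, J. Inst. Math. Jussieu 23 (2024); arXiv:2202.08067.
\bibitem{CEO} J. Chabert, S. Echterhoff and H. Oyono-Oyono, \emph{Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture}, Geom. Funct. Anal. 14 (2004), 491--528.
\bibitem{ConnesSurvey} A. Connes, \emph{A survey of foliations and operator algebras}, Proc. Sympos. Pure Math. 38, Part 1 (1982), 521--628.
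\bibitem{ConnesTFC} A. Connes, \emph{Cyclic cohomology and the transverse fundamental class of a foliation}, Pitman Res. Notes Math. 123 (1986), 52--144.
\bibitem{ConnesBook} A. Connes, \emph{Noncommutative geometry}, Academic Press, 1994.
\bibitem{DT} J. Deng and G. Tian, \emph{Higher-order derivatives and their applications to diffeomorphism groups}, arXiv:2610.40062.
\bibitem{FS} Y. Freund and R. Schapire, \emph{Adaptive game playing using multiplicative weights}, Games Econom. Behav. 29 (1999), 79--103.
\bibitem{Go} I. Goldbring, \emph{Hilbert's fifth problem for local groups}, Ann. of Math. 172 (2010), 1269--1314.
\bibitem{GWXY} S. Gong, J. Wu, Z. Xie and G. Yu, \emph{The Novikov conjecture, the group of diffeomorphisms and continuous fields of Hilbert--Hadamard spaces}, arXiv:2310.01219.
\bibitem{GKO} A. Gonz\'alez-L\'opez, N. Kamran and P. Olver, \emph{Lie algebras of vector fields in the real plane}, Proc. London Math. Soc. 64 (1992), 339--368.
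\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005), 243--268.
\bibitem{GWY} E. Guentner, R. Willett and G. Yu, \emph{Dynamical complexity and controlled operator K-theory}, Ast\'erisque 451 (2024).
\bibitem{HK} N. Higson and G. Kasparov, \emph{E-theory and KK-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001), 23--74.
\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. 12 (2002), 330--354.
\bibitem{HS} M. Hilsum and G. Skandalis, \emph{Morphismes K-orient\'es d'espaces de feuilles et fonctorialit\'e en th\'eorie de Kasparov}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 325--390.
\bibitem{Ho} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.
\bibitem{Hof} K. H. Hofmann, \emph{Lie algebras with subalgebras of co-dimension one}, Illinois J. Math. 9 (1965), 636--643.
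\bibitem{Ka} G. Kasparov, \emph{Equivariant KK-theory and the Novikov conjecture}, Invent. Math. 91 (1988), 147--201.
\bibitem{KT} J. Kleinberg and \'E. Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships}, J. ACM 49 (2002), 616--639.
\bibitem{LG} P.-Y. Le Gall, \emph{Th\'eorie de Kasparov \'equivariante et groupo\"{\i}des I}, K-Theory 16 (1999), 361--390.
\bibitem{MZ} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.
\bibitem{OA1} OpenAI, \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprint, September 2026.
\bibitem{OA2} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, preprint, September 2026.
\bibitem{Pat} A. L. T. Paterson, \emph{The analytic index for proper, Lie groupoid actions}, Contemp. Math. 282 (2001), 115--135.
\bibitem{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse Baum--Connes conjecture and groupoids}, Topology 41 (2002), 807--834.
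\bibitem{Torpe} A. M. Torpe, \emph{K-theory for the leaf space of foliations by Reeb components}, J. Funct. Anal. 61 (1985), 15--71.
\bibitem{Tu1} J.-L. Tu, \emph{La conjecture de Novikov pour les feuilletages hyperboliques}, K-Theory 16 (1999), 129--184.
\bibitem{Tu2} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, K-Theory 17 (1999), 215--264.
\bibitem{Yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which admit a uniform embedding into Hilbert space}, Invent. Math. 139 (2000), 201--240.
\bibitem{Zi} R. J. Zimmer, \emph{Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups}, Israel J. Math. 75 (1991), 65--80.
\end{thebibliography}

\end{document}
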